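\documentclass[12pt,a4paper,oneside]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=22mm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\prk}{prk}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cP}{\mathcal P}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\begin{document}

\title[Dimension-free testing of partition rank]{Dimension-free testing of partition rank and of restriction-closed tensor properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, over every field, the property of having partition rank at most $r$
can be tested from a number of entries that does not depend on the size of the tensor.
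If a tensor of order $d$ is $\varepsilon$-far from this property, then a random subtensor
with sides $(2r+1)^{C(d)}\varepsilon^{-1}\ln(2/\varepsilon)$ is likely to violate it, and a
violation can be found with $O_{d,r}(1/\varepsilon)$ adaptive queries, which is optimal in
$\varepsilon$. This answers a question of Jin, Kwan, Sauermann, and Wang, who treated $r=1$.
More generally, a tensor property preserved by linear maps is either testable with
$O(1/\varepsilon)$ queries or not testable at all, and we determine which case occurs.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field, let $d\ge2$, and let $X=X_1\times\ldots\times X_d$ be a product of
nonempty finite sets. For $I\subset[d]=\{1,\ldots,d\}$, we write $X_I$ and $x_I$ for the
projections of $X$ and of $x\in X$ to the coordinates in $I$.
A \emph{tensor} is a function $T\colon X\to K$. Its \emph{partition rank} $\prk T$
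(see~\cite{Nas}) is the least number of products $A(x_I)B(x_{I^c})$,
$\varnothing\ne I\ne[d]$, whose sum is $T$. Allowing only $|I|=1$ gives the \emph{slice rank}.
A \emph{grid} is a nonempty set $S=S_1\times\ldots\times S_d\subset X$, and the numbers $|S_a|$
are its \emph{sides}.

For a class of tensors $\cP$ and a probability measure $\mu$ on $X$, put
\[
\dist_\mu(T,\cP):=\min\bigl\{\mu(T\ne H)\colon H\in\cP\cap K^X\bigr\}.
\]
Throughout, $x^1,x^2,\ldots$ are independent points with law $\mu$, and $\Gamma_m$ is the
smallest grid containing $x^1,\ldots,x^m$. Our first result shows that a tensor far from
low partition rank reveals this on a small random grid.

\begin{theorem}\label{th-main}
Let $d\ge2$ and $r\ge1$. There are constants $C(d)$, $C(d,r)$, and $k=k(d,r)$ such that the
following holds for every field $K$, every $X$ and $\mu$, and every $\varepsilon\in(0,1)$.
If $\dist_\mu(T,\{\prk\le r\})>\varepsilon$, then
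\begin{enumerate}
\item[(i)] $\PP(\prk T|_{\Gamma_m}>r)\ge2/3$ for all
$m\ge(2r+1)^{C(d)}\varepsilon^{-1}\ln(2/\varepsilon)$;
\item[(ii)] $\PP(\prk T|_{\Gamma_k}>r)\ge\varepsilon^k$;
\item[(iii)] an adaptive algorithm that samples at most $C(d,r)/\varepsilon$ points and reads at
most $C(d,r)/\varepsilon$ entries of $T$ finds, with probability at least $2/3$, a grid $S$ with
sides at most $k$ and $\prk T|_S>r$.
\end{enumerate}
The value $C(d)=d^22^{d+2}$ is admissible. The same statements hold for the slice rank.
\end{theorem}

For the uniform measure, (ii) is a removal lemma with a polynomial bound: if all but a
$\delta$-fraction of the $k\times\ldots\times k$ subtensors (with repeated indices allowed) have
partition rank at most $r$, then changing at most a $\delta^{1/k}$-fraction of the entries makes
the partition rank at most the same number $r$.

For matrices the problem is well understood. Krauthgamer and Sasson~\cite{KS} tested rank at most
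$r$ with $O(r^2/\varepsilon^2)$ queries. This was improved to $O(r^2/\varepsilon)$ adaptive queries
in~\cite{LWW} and, up to logarithms, to as many nonadaptive queries in~\cite{BLWZ}.
For tensors of higher order, Jin, Kwan, Sauermann, and Wang~\cite{JKSW} proved a removal lemma for
partition rank one, with subtensors of side $2^{d-1}$, as a step in their work on the polynomial
Littlewood--Offord problem. In~\cite[Section~1.1.4]{JKSW} they asked about the quantitative
aspects of this lemma and about testers more efficient than sampling subtensors, and they
posed the following problem:

\smallskip
\noindent
{\it Can partition rank, and other notions of tensor rank, be tested beyond rank one?}
\smallskip

They also remarked that a straightforward generalization of their lemma does not seem possible.
One obstacle is that the rank need not be visible on subtensors of the expected size: an example of
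Gowers (see~\cite{Kar}) has slice rank $4$, although its $4\times4\times4$ subtensors all have
slice rank at most $3$. Another is that the condition $\prk T\le r$ is in general not given by
polynomial equations~\cite{BD}. Theorem~\ref{th-main} solves the problem for all $d$, $r$, and $K$.

Subtensors of tensors of high rank were studied by Karam~\cite{Kar}, Draisma and Karam~\cite{DK},
Bri\"et and Castro-Silva~\cite{BC}, and Methawisal~\cite{Met}. Their subtensors retain only part of
the partition rank, and the distance to low rank plays no role there.
Blatter, Draisma, and Rupniewski~\cite{BDR} showed that over a finite field $\prk T\le r$ holds as
soon as it holds for \emph{all} subtensors of some unspecified bounded size. Over finite alphabets
one may also approach testability through hypergraph regularity~\cite{RS}, but that method does
not give polynomial bounds.

\begin{remark}
The order $1/\varepsilon$ in (iii) is optimal, and so is the dependence on $\varepsilon$ in (i), up
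to the logarithm; see Example~\ref{ex-lower}. In contrast with (i), our constants in (ii) and (iii)
are not polynomial in $r$. We count only queries and make no claims about running time.
\end{remark}

\subsection{Restriction-closed properties}

We identify $T$ with the multilinear form on $K^{X_1}\times\ldots\times K^{X_d}$ whose coefficients
are $T(x)$. A \emph{restriction} of $T$ to $Y=Y_1\times\ldots\times Y_d$ is a tensor
$y\mapsto T(v_{1,y_1},\ldots,v_{d,y_d})$, where $v_{a,y_a}\in K^{X_a}$ are arbitrary vectors.
Subtensors are a special case. A \emph{restriction-closed property} is a nonempty class $\cP$ of
tensors of order $d$ over $K$ that contains all restrictions of its members.

A \emph{tester} for $\cP$ is a randomized algorithm that may sample points from $\mu$ and query
entries of $T$ adaptively. With probability at least $2/3$ it must accept if $T\in\cP$ and reject
if $\dist_\mu(T,\cP)>\varepsilon$. It is \emph{one-sided} if it never rejects a member of $\cP$.
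The next theorem describes all testable restriction-closed properties.

\begin{theorem}\label{th-dich}
For a restriction-closed property $\cP$ over any field, the following are equivalent.
\begin{enumerate}
\item[(a)] For $\varepsilon=1/2$ and the uniform measure, $\cP$ has a tester whose number of
queries is bounded independently of $X$.
\item[(b)] There is $k$ such that $T\in\cP$ whenever all restrictions of $T$ to $[k]^d$ are in $\cP$.
\item[(c)] There is $C$ such that, for all $X$, $\mu$, and $\varepsilon\in(0,1)$, $\cP$ has a
one-sided tester making at most $C/\varepsilon$ queries.
\item[(d)] There is $k$ such that $\dist_\mu(T,\cP)>\varepsilon$ always implies
$\PP(T|_{\Gamma_k}\notin\cP)\ge\varepsilon^k$.
\end{enumerate}
These conditions hold if $K$ is finite, and also if $\cP\cap K^X$ is Zariski closed for every $X$.
\end{theorem}

In the last two cases, condition (b) itself is due to Blatter, Draisma, and Rupniewski~\cite{BDR}
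and to Draisma~\cite{Dr}, respectively. These cases include bounded analytic rank, border rank, and
border partition rank. Over infinite fields (b) can fail; see Example~\ref{ex-nontest}.
Since a property defined by one forbidden restriction satisfies (b) by definition, we also obtain
the following statement, which covers bounded subrank.

\begin{corollary}
For every tensor $T_0$ over any field there is $k$ with the following property. If $T$ is at
distance greater than $\varepsilon$ from the class of tensors that do not have $T_0$ as a
restriction, then $T_0$ is a restriction of $T|_{\Gamma_k}$ with probability at least $\varepsilon^k$.
\end{corollary}

By contrast, the removal lemma for a forbidden subgraph has a polynomial bound only when the
subgraph is bipartite~\cite{Alon}.

\subsection{Ingredients of the proof}

The main step is algebraic. Given a decomposition of $T$ on a grid, we rewrite its factors as
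polynomials in a few slices of $T$. These slices are defined on all of $X$, so the decomposition
extends to $X$ with the same number of terms. The possible extensions lie in a few linear spaces of
bounded dimension, and such spaces can be checked by sampling.

A tensor of \emph{type} $I$ and \emph{order} $|I|$, where $\varnothing\ne I\subset[d]$, is a
function $X_I\to K$. A \emph{format} consists of variables $y_1,\ldots,y_N$, with assigned types
$I_1,\ldots,I_N$, and a $K$-linear combination $\Phi$ of monomials $y_{\alpha_1}\cdots y_{\alpha_s}$
for which $I_{\alpha_1},\ldots,I_{\alpha_s}$ partition $[d]$. Its \emph{value} at a family
$h=(h_1,\ldots,h_N)$ of tensors of these types is the tensor
\[
\Phi(h)(x):=\Phi\bigl(h_1(x_{I_1}),\ldots,h_N(x_{I_N})\bigr).
\]
A restriction of a family is formed by using the same vectors $v_{a,y_a}$ for all its members.
By multilinearity, evaluation of a format commutes with restriction.

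We call $\Phi$ a \emph{$\cP$-format} if all its values, on all sets $X$, belong to $\cP$.
We say that $\cP$ has \emph{size at most $N$} if every member of $\cP$ is a value of a
$\cP$-format with at most $N$ variables. Such a class, if nonempty, is restriction-closed.

The \emph{slices} of $T$ through a grid $P$ are the tensors
\[
T_{I,p}(x_I):=T(x_I,p_{I^c}),\qquad \varnothing\ne I\subset[d],\quad p\in P.
\]
Let $W(P)\subset K^X$ be the span of the products of such slices whose types partition $[d]$.
Taking $I=[d]$ shows that $T\in W(P)$. There are at most $d^d$ partitions of $[d]$, and if the
sides of $P$ are at most $s$, a partition into $q$ parts gives at most $s^{d(q-1)}$ products. Hence
\begin{equation}\label{eq-dim}
\dim W(P)\le D(s):=d^ds^{d(d-1)}.
\end{equation}

\begin{theorem}\label{th-rec}
Let $\cP$ have size at most $N$, where $N\ge1$, and put $Q=(N+1)^{2^d}$. Let $T$ be a tensor on $X$
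and let $S^1\subset S^2\subset\ldots\subset S^{2Q}$ be grids, not necessarily distinct, with
$T|_{S^{2Q}}\in\cP$. Then there are an index $t<2Q$, a grid $P\subset S^t$ with sides at most $Q$,
and a tensor $H\in W(P)\cap\cP$ such that $H=T$ on $S^{t+1}$.
\end{theorem}

For matrices this amounts to recovering a matrix of low rank from a few rows and columns.
For higher order, it is known that a tensor of bounded partition rank is a polynomial in boundedly
many of its contractions; see~\cite{BDLZ}, which builds on~\cite{BDE}. There the number of terms
may grow. What we need is that $H$ belongs to the \emph{same} class $\cP$, whatever $T$ does outside
the grid. Combined with sampling, this gives the following result.

\begin{theorem}\label{th-test}
Let $\cP$ be nonempty and of size at most $N$, where $N\ge1$. There are $k$ and $C$, depending only
on $d$ and $N$, such that if $\varepsilon\in(0,1)$ and $\dist_\mu(T,\cP)>\varepsilon$, then
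\begin{enumerate}
\item[(i)] $\PP(T|_{\Gamma_m}\notin\cP)\ge2/3$ for all
$m\ge(N+1)^{d^22^{d+2}}\varepsilon^{-1}\ln(2/\varepsilon)$;
\item[(ii)] $\PP(T|_{\Gamma_k}\notin\cP)\ge\varepsilon^k$;
\item[(iii)] an algorithm using at most $C/\varepsilon$ samples and queries finds, with probability
at least $2/3$, a grid $S$ with sides at most $k$ and $T|_S\notin\cP$.
\end{enumerate}
\end{theorem}

Theorem~\ref{th-main} is the case $N=2r$. Indeed, the tensors of partition rank at most $r$ are
exactly the values of the formats $y_1y_1'+\ldots+y_ry_r'$ in which $y_i$ and $y_i'$ have
complementary types. For the slice rank one takes all $y_i$ of order one. In the same way,
ordinary tensor rank at most $r$ is covered with $N=dr$.

For Theorem~\ref{th-dich} we need one more ingredient, which is related to the parametrization
theorems of~\cite{BDES} and~\cite{BDR}.

\begin{theorem}\label{th-size}
A restriction-closed property has finite size if it satisfies condition {\rm(b)} of
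Theorem~\ref{th-dich}, if it is Zariski closed, or if $K$ is finite.
\end{theorem}

\subsection{Structure of the paper}

Section~\ref{sect-rec} contains the proof of Theorem~\ref{th-rec}, and Section~\ref{sect-test}
derives Theorem~\ref{th-test} from it. These two sections use only linear algebra and elementary
probability. Theorems~\ref{th-size} and~\ref{th-dich} are proved in Section~\ref{sect-dich}.
Section~\ref{sect-ex} gives lower bounds and a property that cannot be tested.

\section{Reconstruction from slices}\label{sect-rec}

\subsection{Lemmas on representations}

Fix $\cP$ and a tensor $T$ on $X$. We use the following immediate observation. If each variable
$y_\alpha$ of a $\cP$-format is replaced by a linear combination (possibly zero) of monomials in new
variables, and the types in each of these monomials partition $I_\alpha$, then the result is again a
$\cP$-format.

A \emph{$(j,M,P)$-representation} on a grid $S$ is a triple $(\Phi,g,u)$ in which $\Phi$ is a
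$\cP$-format, $g$ is a finite family of slices of $T$ through the grid $P$, $u$ is a family of at
most $M$ tensors of order at most $j$, and
\[
\Phi(g,u)=T\quad\text{on }S.
\]
We call the members of $u$ \emph{auxiliary}. A representation on $S$ is also one on every smaller
grid. It is \emph{minimal on $S$} if no $(j,M,P)$-representation on $S$ has fewer auxiliary tensors
of order $j$.

Let $|I|=j$ and let $u_1,\ldots,u_e$ be the auxiliary tensors of type $I$. No monomial of $\Phi$
contains two variables of type $I$, so
\begin{equation}\label{eq-linear}
\Phi(g,u)(x)=\sum_{i=1}^e u_i(x_I)G_i(x_{I^c})+G_0(x),
\end{equation}
where $G_0,\ldots,G_e$ are polynomials in the members of $g$ and in the auxiliary tensors of types
other than $I$. When $I=[d]$, the set $X_{I^c}$ is a point and $G_1,\ldots,G_e$ are constants.

\begin{lemma}\label{lem-indep}
If the representation is minimal on $S$, then $G_1,\ldots,G_e$ are linearly independent on $S_{I^c}$.
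\end{lemma}

\begin{proof}
Otherwise, after renumbering, $G_e=\sum_{i<e}\lambda_iG_i$ on $S_{I^c}$. Put the variable
corresponding to $u_e$ equal to zero in $\Phi$, and replace $u_i$ by $u_i+\lambda_iu_e$ for $i<e$.
The new format is a $\cP$-format, and by \eqref{eq-linear} its value on $S$ is unchanged. It uses
fewer auxiliary tensors of order $j$, a contradiction.
\end{proof}

\begin{lemma}\label{lem-elim}
Let $j\ge1$ and let $P\subset S\subset S'$ be grids. Suppose that some $(j,M,P)$-representation on
$S'$ is minimal on $S$. Then there is a $(j-1,M(M+1),P')$-representation on $S'$, where
$P\subset P'\subset S$ and each side of $P'$ exceeds the corresponding side of $P$ by at most $M$.
\end{lemma}

\begin{proof}
Consider a type $I$ of order $j$ that occurs among the auxiliary tensors. By Lemma~\ref{lem-indep},
there are points $p^1,\ldots,p^e\in S$ for which the matrix $\bigl(G_i(p^l_{I^c})\bigr)_{i,l\le e}$
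is invertible. Doing this for each such $I$, we choose at most $M$ points in total. Let $P'$ be the
smallest grid containing $P$ and these points.

If $x\in S'$, then $(x_I,p^l_{I^c})\in S'$, because $S'$ is a grid. Evaluating \eqref{eq-linear} at
this point gives
\[
\sum_{i=1}^e G_i(p^l_{I^c})\,u_i(x_I)=T_{I,p^l}(x_I)-G_0(x_I,p^l_{I^c}),\qquad l=1,\ldots,e.
\]
Solving this system, we find constants $c_{il}\in K$ such that
\begin{equation}\label{eq-solve}
u_i=\sum_{l=1}^e c_{il}\bigl(T_{I,p^l}-G_0(\,\cdot\,,p^l_{I^c})\bigr)\quad\text{on }S'_I.
\end{equation}

Take a monomial of $G_0$ and fix the coordinates outside $I$ to be those of $p^l$. A factor of type
$J$ becomes a constant if $J\cap I=\varnothing$, and a tensor of type $J\cap I$ otherwise. The
nonempty sets $J\cap I$ partition $I$. The nonconstant factors are of two kinds.
A slice $T_{J,p}$ with $p\in P$ becomes the slice $T_{J\cap I,p'}$, where
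$p'=(p^l_J,p_{J^c})\in P'$. An auxiliary tensor has $|J|\le j$ and $J\ne I$, so it becomes a tensor
of order $|J\cap I|\le j-1$.

Let the new auxiliary family consist of the old auxiliary tensors of order less than $j$, together
with all tensors of order less than $j$ just obtained from auxiliary tensors. Each of the latter is
determined by an old auxiliary tensor and a pair $(I,l)$. So the new family has at most $M+M^2$
members.

The right-hand side of \eqref{eq-solve} is a linear combination of products of slices through $P'$
and new auxiliary tensors, and the types in each product partition $I$. We substitute these
expressions into $\Phi$, for all $I$ at once. This gives a $\cP$-format, and by \eqref{eq-solve} its
value on $S'$ is still $T$.
\end{proof}

\subsection{Proof of Theorem \ref{th-rec}}

Put $M_d=N$ and $M_{j-1}=M_j(M_j+1)$ for $1\le j\le d$. Since $M_{j-1}+1\le(M_j+1)^2$, we have
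$M_0+1\le Q$. Put $L_j=2\prod_{i=1}^j(M_i+1)$, so that $L_0=2$ and $L_d=2M_0/N\le2Q$.

We show by downward induction on $j$ that there are an interval $[a,b]\subset[1,2Q]$ containing at
least $L_j$ integers, a grid $P\subset S^a$ with sides at most $1+\sum_{i>j}M_i$, and a
$(j,M_j,P)$-representation on $S^b$.

For $j=d$, take $[a,b]=[1,2Q]$ and let $P$ be one point of $S^1$. By assumption,
$T|_{S^{2Q}}=\Phi(u)$ for a $\cP$-format with at most $N$ variables. We extend the members of $u$ to
$X$ arbitrarily.

Suppose that the claim holds for some $j\ge1$. For $a\le t\le b$, let $\nu(t)$ be the least number
of auxiliary tensors of order $j$ in a $(j,M_j,P)$-representation on $S^t$. The function $\nu$ is
nondecreasing and takes values in $\{0,\ldots,M_j\}$. Hence it is constant on an interval $[a',b']$
containing at least $L_j/(M_j+1)=L_{j-1}$ integers. A representation that is minimal on $S^{b'}$ is
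then minimal on $S^{a'}$ as well. Lemma~\ref{lem-elim}, with $S=S^{a'}$ and $S'=S^{b'}$, gives the
claim for $j-1$.

For $j=0$ there are no auxiliary tensors, so $H=\Phi(g)$ belongs to $W(P)\cap\cP$. It equals $T$ on
$S^b$, and $b\ge a+1$, so we may take $t=a$. Finally, $M_i\le M_{i-1}-M_i$, and therefore the sides
of $P$ are at most $1+M_0\le Q$.
\qed

\section{Proof of Theorem \ref{th-test}}\label{sect-test}

Fix $\mu$ and $\varepsilon$. We say that a set $Y\subset X$ \emph{controls} a linear space
$W\subset K^X$ if every $F\in W$ vanishing on $Y$ satisfies $\mu(F\ne0)\le\varepsilon$.

\begin{lemma}\label{lem-sample}
Let $\dim W\le D$. The probability that $\{x^1,\ldots,x^m\}$ does not control $W$ is at most
$2^De^{-\varepsilon m/2}$. The probability that $\{x^1,\ldots,x^D\}$ controls $W$ is at least
$\varepsilon^D$.
\end{lemma}

\begin{proof}
Let $W_i$ be the space of functions in $W$ that vanish at $x^1,\ldots,x^i$, and let $E_i$ be the
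event that these points do not control $W$. Then $E_{i+1}\subset E_i$. On $E_i$, some $F\in W_i$ has
$\mu(F\ne0)>\varepsilon$, so $\dim W_{i+1}<\dim W_i$ with conditional probability at least
$\varepsilon$. Thus
\[
\EE\bigl[2^{\dim W_{i+1}}\mathbf 1_{E_{i+1}}\bigr]
\le(1-\varepsilon/2)\,\EE\bigl[2^{\dim W_i}\mathbf 1_{E_i}\bigr],
\]
which gives the first claim. Also, with probability at least $\varepsilon^D$, for every $i<D$ either
$E_i$ fails or $\dim W_{i+1}<\dim W_i$. In that case some $E_i$ fails or $W_D=0$, and so $E_D$ fails.
\end{proof}

Assume that $\dist_\mu(T,\cP)>\varepsilon$. Since $H-T\in W(P)$ for every $H\in W(P)$,
\begin{equation}\label{eq-control}
\text{if $Y$ controls $W(P)$, then no $H\in W(P)\cap\cP$ equals $T$ on $Y$.}
\end{equation}
Let $Q=(N+1)^{2^d}$, and let $D(s)$ be as in \eqref{eq-dim}.

\smallskip
\emph{Proof of (i).} We use a sample compression argument in the sense of Littlestone and
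Warmuth~\cite{LW}. Put $s=dQ$ and $B=Q^{2d^2}$. As $d\le Q$, we have $s\le B$ and $D(s)\le B$.
Let $\lambda=\ln(2/\varepsilon)>1/2$. The class $\cP$ is closed under taking subtensors, so it
suffices to consider $m=\lceil B^2\lambda/\varepsilon\rceil$.

Suppose that $T|_{\Gamma_m}\in\cP$. Theorem~\ref{th-rec}, with all $S^t$ equal to $\Gamma_m$, gives
a grid $P\subset\Gamma_m$ with sides at most $Q$ and a tensor $H\in W(P)\cap\cP$ equal to $T$ on
$\Gamma_m$. There is a set $J\subset[m]$ with $|J|=s$ such that $P$ lies in the smallest grid
$\Gamma_J$ containing the points $x^i$, $i\in J$. Then $H\in W(\Gamma_J)$, and by
\eqref{eq-control} the other $m-s$ points do not control $W(\Gamma_J)$.

For each fixed $J$, these $m-s$ points are independent of $\Gamma_J$. Lemma~\ref{lem-sample} and a
union bound over $J$ give
\[
\PP(T|_{\Gamma_m}\in\cP)\le m^s2^{D(s)}e^{-\varepsilon(m-s)/2}
\le\exp\bigl(B\ln m+2B-B^2\lambda/2\bigr).
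\]
Since $m\le B^2(2/\varepsilon)^2$, we have $\ln m\le(4\ln B+2)\lambda$. So the exponent is at most
$B\lambda(4\ln B+6-B/2)$, which is less than $-2$ because $B\ge2^{32}$.

\smallskip
\emph{Proof of (ii).} By Theorem~\ref{th-rec} and \eqref{eq-control}, for any grids
$S^1\subset\ldots\subset S^{2Q}$,
\begin{equation}\label{eq-chain}
\text{if $S^{t+1}$ controls $W(S^t)$ for every $t<2Q$, then $T|_{S^{2Q}}\notin\cP$.}
\end{equation}
Put $s_1=1$, $s_{t+1}=s_t+D(s_t)$, $k=s_{2Q}$, and $S^t=\Gamma_{s_t}$. By Lemma~\ref{lem-sample},
conditionally on the first $s_t$ points, $S^{t+1}$ controls $W(S^t)$ with probability at least
$\varepsilon^{s_{t+1}-s_t}$. Hence the hypothesis of \eqref{eq-chain} holds with probability at
least $\varepsilon^{k-1}$.

\smallskip
\emph{Proof of (iii).} The algorithm builds grids $S^t$ with sides at most $s_t$, starting from any
single point $S^1$. Given $S^t$ with $t<2Q$, it samples a set $Y$ of
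\[
\bigl\lceil2\varepsilon^{-1}\bigl(D(s_t)+\ln(6Q)\bigr)\bigr\rceil
\]
new points. By Lemma~\ref{lem-sample}, $Y$ fails to control $W(S^t)$ with probability at most $1/(6Q)$.

For each $x\in Y$, the algorithm reads the entries $T(x_I,p_{I^c})$ with $p\in S^t$, of which there
are at most $(s_t+1)^d$. It then knows the vector of values at $x$ of all the products spanning
$W(S^t)$. It selects $Y'\subset Y$ whose vectors form a basis of the span of all these vectors.
Then $|Y'|\le D(s_t)$, and a function in $W(S^t)$ that vanishes on $Y'$ vanishes on $Y$. Let
$S^{t+1}$ be the smallest grid containing $S^t\cup Y'$.

At the end the algorithm reads $T$ on $S=S^{2Q}$. With probability at least $2/3$ the hypothesis of
\eqref{eq-chain} holds, and so $T|_S\notin\cP$. The total number of samples and queries is at most
$C(d,N)/\varepsilon$.
\qed

\section{Characterization of testable properties}\label{sect-dich}

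\subsection{Lemmas on families of high rank}

In this subsection $d\ge1$ is arbitrary. A tensor of type $I$ is regarded as a multilinear form in
vector variables $v_a\in V_a$, $a\in I$, where the spaces $V_a$ are finite-dimensional. A nonzero
linear form has infinite partition rank, and the zero form has partition rank $0$.
For a family $g=(g_\alpha)$ with types $I_\alpha$, let $\rho(g)$ be the least partition rank of a
nontrivial linear combination of members of the same type, with $\rho=\infty$ for the empty family.
Restriction does not increase $\rho$.

For $k\ge1$, let $g^{(k)}$ be the family of all forms $g_\alpha\bigl((v_{a,j_a})_{a\in I_\alpha}\bigr)$
in the $dk$ vector variables $v_{a,j}\in V_a$, $j\in[k]$. The values of $g^{(k)}$ are exactly the
restrictions of $g$ to $[k]^d$. The type of a member of $g^{(k)}$ determines $I_\alpha$ and all the
indices $j_a$, and so $\rho(g^{(k)})=\rho(g)$.

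Our aim is Lemma~\ref{lem-univ}. Universality theorems of this kind, under various assumptions on
the field, are due to Kazhdan and Ziegler~\cite{KZ}; see also~\cite{BDDE,LZ}. We include a proof
because we need mixed types and arbitrary fields. The first two lemmas follow arguments
from~\cite{Dr,BDE,BDLZ}.

\begin{lemma}\label{lem-dense}
Let $K$ be infinite and let $g$ consist of $N$ forms in $d$ vector variables. If $\rho(g)>2^dN$,
then no nonzero polynomial vanishes at all the points $g(v)\in K^N$.
\end{lemma}

\begin{proof}
Let $F$ be such a polynomial of least degree. It is not constant. Suppose that all its partial
derivatives are zero. Then $K$ has characteristic $p>0$ and $F=\sum_ib_iF_i^p$, where the
$b_i\in K$ are linearly independent over the subfield of $p$-th powers and the $F_i$ are polynomials
over $K$ of smaller degree. Each $F_i$ then vanishes at all $g(v)$, which contradicts minimality.

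So we may choose a type $I$ that is maximal under inclusion among the $I_\alpha$ with
$\partial_\alpha F\ne0$. By minimality of the degree, there is $v$ such that the numbers
$c_\alpha=(\partial_\alpha F)(g(v))$ with $I_\alpha=I$ are not all zero.

Replace $v_a$ by $v_a+t_aw_a$ for $a\in I$. Since $K$ is infinite, $F\circ g$ becomes the zero
polynomial in the $t_a$. Apply $\prod_{a\in I}\partial/\partial t_a$ at $t=0$. The chain rule gives
\[
\sum_{\{J_1,\ldots,J_s\}}\ \sum_{\beta_1,\ldots,\beta_s}
(\partial_{\beta_1}\cdots\partial_{\beta_s}F)(g(v))
\prod_{l=1}^sg_{\beta_l}(w_{J_l},v_{I_{\beta_l}\setminus J_l})=0,
\]
where the outer sum is over the partitions of $I$ and the inner sum is over the indices with
$I_{\beta_l}\supset J_l$. By the maximality of $I$, the terms with $s=1$ add up to
$\sum_{I_\alpha=I}c_\alpha g_\alpha(w)$. Every other term has a factor
$g_\beta(w_J,v_{I_\beta\setminus J})$ with $\varnothing\ne J\subsetneq I$, and there are at most
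$2^dN$ such factors. Grouping the terms by these factors, we obtain $\rho(g)\le2^dN$.
\end{proof}

\begin{lemma}\label{lem-count}
Fix a list of at most $N$ types and let $k>2R+N$. There is a nonzero polynomial in the entries of a
family $h$ of these types on $[k]^d$ that vanishes whenever $\rho(h)\le R$.
\end{lemma}

\begin{proof}
If $\rho(h)\le R$, then some member, of order $j$ say, is a linear combination of the other members
of its type plus at most $R$ products. There are finitely many ways to choose this member and the
types of the factors. For each choice, its $k^j$ entries are polynomials in the entries of the other
members and in at most $N+2Rk^{j-1}<k^j$ further parameters. The entries of $h$ thus depend
polynomially on fewer parameters than there are entries, and so they satisfy a nonzero polynomial
relation. We take the product of these relations over all choices.
\end{proof}

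\begin{lemma}\label{lem-univ}
For every field $K$ and all $d,N,k$ there is $R$ with the following property. If $g$ has at most $N$
members and $\rho(g)>R$, then every family of the same types on $[k]^d$ is a restriction of $g$.
\end{lemma}

\begin{proof}
Passing to $g^{(k)}$, we see that it suffices to prove, for all $d$ and $N$, that the map
$v\mapsto g(v)$ is surjective when $\rho(g)$ is large.

First let $|K|=q<\infty$, let $\chi$ be a nontrivial additive character, and let $v$ be uniform.
Given a nonzero vector $c$, let $I$ be maximal among the $I_\alpha$ with $c_\alpha\ne0$, and put
$f=\sum_{I_\alpha=I}c_\alpha g_\alpha$. Every other nonzero term $c_\beta g_\beta$ omits one of the
variables $v_a$, $a\in I$. Applying the Cauchy--Schwarz inequality once in each of these variables,
we get
\[
\Bigl|\EE\,\chi\Bigl(\sum_\alpha c_\alpha g_\alpha(v)\Bigr)\Bigr|^{2^{|I|}}\le\EE\,\chi(f(v)).
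\]
If $|I|=1$ and $f\ne0$, the right-hand side is zero. For $|I|\ge2$ we use the theorem of
Janzer~\cite{Jan} and Mili\'cevi\'c~\cite{Mil} in its qualitative form: if $\EE\,\chi(f)\ge\eta>0$,
then $\prk f$ is bounded in terms of $\eta$, $q$, and $|I|$. Hence, for large $R$, all nontrivial
Fourier coefficients of the law of $g(v)$ are less than $q^{-N}$ in modulus. By Fourier inversion,
every value has positive probability.

Now let $K$ be infinite. We use induction on $d$. For $d=1$, the condition $\rho(g)>0$ is linear
independence, and the claim is clear. Let $d\ge2$ and let $(c_\alpha)$ be the desired value.
The members of type $\{d\}$ are linearly independent, so they take the desired values at some
$w_0\in V_d$. Let $U\subset V_d$ be their common kernel. Let $g'$ be the family of the remaining
members, with $V_d$ replaced by $U$. Restricting one variable to a hyperplane lowers the partition
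rank of a form of order at least two by at most one. Therefore $\rho(g')\ge\rho(g)-N$.

Let $g_1,\ldots,g_e$ be the members of $g'$ that involve $v_d$. For $w_1,\ldots,w_e\in U$, let
$g[w]$ consist of the members that do not involve $v_d$, together with the forms
$g_i(\,\cdot\,,w_j)$, $i,j\le e$. This is a family of at most $N^2$ forms in $d-1$ vector variables.
Let $R'$ be the corresponding bound from the induction hypothesis, and put $n=2R'+N^2+1$.

The entries of a restriction of $g[w]$ to $[n]^{d-1}$ are the values of distinct members of
$(g')^{(n)}$, with $v_{d,j}=w_j$. Suppose that $\rho(g)-N>2^{dn}Nn^d$. By Lemma~\ref{lem-dense}, we
can choose $w$ and the restriction so that the polynomial given by Lemma~\ref{lem-count} for $R'$
does not vanish on these entries. Then $\rho(g[w])>R'$.

By induction, there is $v=(v_1,\ldots,v_{d-1})$ at which the members not involving $v_d$ take the
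desired values and $g_i(v,w_j)=\delta_{ij}$. It remains to put
\[
v_d=w_0+\sum_{j=1}^e\bigl(c_j-g_j(v,w_0)\bigr)w_j,
\]
where $g_j(v,w_0)$ is the value of the original form.
\end{proof}

The last lemma is the standard regularization argument; compare~\cite{GT}.

\begin{lemma}\label{lem-reg}
For every function $R\colon\mathbb Z_{\ge0}\to\mathbb Z_{\ge0}$ there is $N_0$ such that every
tensor of order $d$ equals $\Phi(g)$ for some format $\Phi$ and some family $g$ with $N\le N_0$
members and $\rho(g)>R(N)$.
\end{lemma}

\begin{proof}
Start with the family consisting of the tensor itself. Suppose that the current family has $N$
members and $\rho(g)\le R(N)$. Then some member, of order $j$ say, is a linear combination of the
other members of its type plus $R(N)$ products of two tensors of lower order. Here zero products are
allowed, and there are no products if $j=1$. Delete this member, add the factors of the products to
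the family, and substitute in the format.

Let $n_i$ be the number of members of order $i$. At each step the vector $(n_d,\ldots,n_1)$
decreases lexicographically, and its new value is determined by its old value and $j$. So the
possible sequences of these vectors form a finitely branching tree with no infinite branch. By
K\H{o}nig's lemma the tree is finite, which gives $N_0$.
\end{proof}

\subsection{Proof of Theorem \ref{th-size}}

We claim that for every $N$ there is $k(N)$ such that a format with at most $N$ variables is a
$\cP$-format as soon as all its values on $[k(N)]^d$ are in $\cP$.

Under condition (b) we may take $k(N)=k$, because the restrictions to $[k]^d$ of any value of a
format are values of that format on $[k]^d$.

In the other two cases, fix a list of types. The formats with these types form a finite-dimensional
vector space. Let $Z_k$ be the set of those whose values on $[k]^d$ all lie in $\cP$. The sets $Z_k$
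decrease, and their intersection is the set of $\cP$-formats with these types. If $K$ is finite,
they are finite sets. If $\cP$ is Zariski closed, they are Zariski closed, since $\Phi(h)$ is linear
in $\Phi$. In both cases the sequence stabilizes, in the second by Hilbert's basis theorem. There
are finitely many lists of at most $N$ types, and the claim follows.

Let $R(N)$ be the bound of Lemma~\ref{lem-univ} for $N$ and $k(N)$. Given $T\in\cP$, write
$T=\Phi(g)$ as in Lemma~\ref{lem-reg}. By Lemma~\ref{lem-univ}, every value of $\Phi$ on $[k(N)]^d$
is a restriction of $T$ and hence lies in $\cP$. So $\Phi$ is a $\cP$-format, and $\cP$ has size at
most $N_0$.
\qed

\subsection{Proof of Theorem \ref{th-dich}}

Suppose that (b) holds, or $K$ is finite, or $\cP$ is Zariski closed. Then
Theorems~\ref{th-size} and~\ref{th-test} give (c) and (d); the tester rejects only when it has found
a subtensor outside $\cP$. Clearly (c) implies (a). Also, (d) implies (b), since a tensor outside
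$\cP$ is at positive distance from $\cP$ for the uniform measure. It remains to prove that (a)
implies (b) when $K$ is infinite.

Suppose that the tester in (a) makes at most $q\ge1$ queries and that (b) fails. Put $k=10dq^2$ and
choose $T\notin\cP$ whose restrictions to $[k]^d$ all lie in $\cP$. By Lemmas~\ref{lem-reg}
and~\ref{lem-univ}, we can write $T=\Phi(g)$ so that every value of $\Phi$ on $[k]^d$ is a
restriction of $T$, and hence lies in $\cP$.

By Lemma~\ref{lem-univ}, every family $h$ of the same types with sufficiently large $\rho(h)$ has
$g$ as a restriction. So Lemma~\ref{lem-count} provides $n$ and a nonzero polynomial $\Delta$ such
that, for families $h$ on $[n]^d$,
\begin{equation}\label{eq-generic}
\Delta(h)\ne0\quad\Longrightarrow\quad\Phi(h)\notin\cP.
\end{equation}
By a theorem of Erd\H{o}s~\cite{Er}, there is $M$ such that every subset of $[M]^d$ of density at
least $1/2$ contains a grid with all sides equal to $n$. We construct two random tensors on $[M]^d$
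that the tester cannot tell apart.

Let $A\subset K$ be a finite set, and let $h$ be a family on $[M]^d$ whose entries are independent
and uniform in $A$. Put $T_1=\Phi(h)$. If $A$ is large enough, the Schwartz--Zippel lemma and a union
bound show that, with probability at least $9/10$, $\Delta(h|_S)\ne0$ for every grid $S$ with all
sides $n$. Here each $S_a$ is identified with $[n]$ in increasing order. In that case, by
\eqref{eq-generic}, no member of $\cP$ agrees with $T_1$ on such a grid. Hence $T_1$ is at distance
greater than $1/2$ from $\cP$. So the tester accepts $T_1$ with probability at most $1/3+1/10$.

Next let $h'$ be a family on $[k]^d$ with independent uniform entries in $A$, and let
$\pi_a\colon[M]\to[k]$, $a\in[d]$, be independent uniformly random maps. Put
\[
T_2(x)=\Phi(h')\bigl(\pi_1(x_1),\ldots,\pi_d(x_d)\bigr).
\]
This is a restriction of $\Phi(h')\in\cP$. So the tester accepts $T_2$ with probability at least $2/3$.

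Run the tester on $T_1$ and $T_2$ with the same internal randomness, and reveal the entries of $h$
and $h'$ and the values of $\pi_a$ only when a query needs them. As long as every $\pi_a$ is
injective on the indices queried so far, distinct entries of $h$ correspond to distinct entries of
$h'$. We may then give corresponding entries the same value, so that the two runs coincide.
Injectivity fails within $q$ queries with probability at most $dq^2/(2k)=1/20$. Therefore
$2/3\le1/3+1/10+1/20$, a contradiction.
\qed

\section{Examples}\label{sect-ex}

\begin{example}\label{ex-lower}
Let $\cP$ be restriction-closed and let $T_0\notin\cP$ be a tensor on $[n]^d$. For small
$\varepsilon$, put $b=\lfloor1/(2\varepsilon n^d)\rfloor$. Let $X_1=[b]\times[n]$, let $X_a=[n]$ for
$a\ge2$, and let $\mu$ be uniform. Then $X$ consists of $b$ copies of $[n]^d$. Let $T_i$ equal $T_0$
on the $i$-th copy and zero elsewhere. Since $T_i\notin\cP$,
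\[
\dist_\mu(T_i,\cP)\ge\frac1{bn^d}>\varepsilon.
\]
Run a tester with $q$ queries on the zero tensor, which belongs to $\cP$. For some $i$, it queries
the $i$-th copy with probability at most $q/b$. It therefore accepts $T_i$ with probability at least
$2/3-q/b$, and so $q\ge b/3$. Similarly, $T_i|_{\Gamma_m}$ is nonzero with probability at most $m/b$.
Thus both the number of queries and the side of a random grid must be at least of order
$1/\varepsilon$. Repeating every index equally often gives examples on arbitrarily large sets.

If $\cP=\{\prk\le r\}$, then a subtensor outside $\cP$ has nonzero entries for at least $r+1$ values
of $x_1$. Hence
\[
\PP(T_i|_{\Gamma_k}\notin\cP)\le\binom k{r+1}b^{-r-1},
\]
and the power of $\varepsilon$ in Theorem~\ref{th-main}(ii) cannot be less than $r+1$.
\end{example}

\begin{example}\label{ex-nontest}
Let $K$ be infinite and let $d=5$. For $\lambda\in K\setminus\{0,1\}$, let $B_\lambda$ be the
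$2\times4\times4$ tensor given by the matrix pencil
\[
\operatorname{diag}(s,\ t,\ s+t,\ s+\lambda t).
\]
Suppose that $B_\lambda$ is a restriction of $B_{\lambda'}$. The three flattenings of $B_\lambda$
have ranks $2$, $4$, and $4$, so the three linear maps involved are invertible. The zero sets of the
determinants of the two pencils are then projectively equivalent. By the invariance of the
cross-ratio, this leaves at most six values of $\lambda'$ for each $\lambda$. We can therefore
choose $\lambda_1,\lambda_2,\ldots$ so that no $B_{\lambda_k}$ is a restriction of another.

Let $\cP$ consist of the products $B(x_1,x_2,x_3)A(x_4,x_5)$ such that, for some $k$, the tensor $B$
is a restriction of $B_{\lambda_k}$ and the matrix $A$ has rank at most $k$. This class is
restriction-closed. Let $T_k$ be the product of $B_{\lambda_k}$ and the identity matrix of size
$k+1$. All restrictions of $T_k$ to $[k]^5$ lie in $\cP$. However, $T_k\notin\cP$, because the two
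factors of a nonzero product are unique up to scalars. So condition (b) of Theorem~\ref{th-dich}
fails, and $\cP$ cannot be tested with a bounded number of queries, even adaptively and with
two-sided error.
\end{example}

\end{document}
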